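\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\eps{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\m{\mathfrak m}
\newcommand\cK{\mathcal K}
\newcommand\cT{\mathcal T}
\newcommand\cD{\mathcal D}
\newcommand\cW{\mathcal W}
\newcommand\cA{\mathcal A}
\newcommand\cI{\mathcal I}
\newcommand\dd{\mathrm d}
\newcommand\one{\mathbf 1}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[A trimmed Anderson model in two dimensions]{Absolutely continuous spectrum for a two-dimensional trimmed Anderson model at large disorder}
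\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger operator on $\ell^2(\Z^2)$ with independent Cauchy potentials on $2\Z^2$ and no potential elsewhere. At large disorder it is known to be localized outside the spectrum of the trimmed Laplacian. We prove that on any compact subinterval of $(2,4)\cup(4,6)$ its spectrum is almost surely purely absolutely continuous, for all sufficiently large disorder. Thus an ergodic nearest neighbor Schr\"odinger operator with a real independent potential can have both a localized and an extended phase in two dimensions. This disproves the two-dimensional part of a conjecture of Elgart and Sodin. The extended states come from L\'evy flights, carried by Bloch waves that almost vanish on the random sites.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a periodic subset of $\Z^d$. The $\Gamma$-trimmed Anderson model is the random operator
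\begin{equation}\label{model}
H_{\omega,\lambda}=-\Delta+\lambda\sum_{x\in\Gamma}\omega_x\one_{\{x\}}\quad\text{on}\quad\ell^2(\Z^d),
\end{equation}
where $-\Delta$ is the discrete Laplacian, with spectrum $[0,4d]$, the $\omega_x$ are independent and identically distributed, and $\lambda>0$. For large $\lambda$ most sites of $\Gamma$ act as obstacles. The natural comparison operator is therefore the trimmed Laplacian $-\Delta_\Gamma$, the restriction of $-\Delta$ to $\ell^2(\Z^d\setminus\Gamma)$. Outside $\sigma(-\Delta_\Gamma)$ large disorder produces localization. We show that inside $\sigma(-\Delta_\Gamma)$ there can be absolutely continuous spectrum, even if $d=2$.

\subsection{Localization and delocalization for trimmed Anderson models}
Rojas-Molina \cite{R} and Elgart and Klein \cite{EK} proved Wegner estimates and localization at the bottom of the spectrum for trimmed models with bounded nonnegative potentials. At large disorder the results of \cite{EK} reach every energy below $E_\Gamma=\inf\sigma(-\Delta_\Gamma)$. Elgart and Sodin \cite[Theorem~1]{ES} extended this to every energy outside $\sigma(-\Delta_\Gamma)$, for H\"older continuous distributions with a finite moment of some positive order. This class contains the Cauchy distribution. They conjectured \cite[Conjecture~1.5]{ES} that on an interval in the absolutely continuous spectrum of $-\Delta_\Gamma$ large disorder gives localization if $d=2$, and absolutely continuous spectrum if $d\ge3$.

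Less is known about these intervals. Kirsch and Krishna \cite{KK} found absolutely continuous spectrum for trimmed wave guides, on an invariant subspace of functions that vanish on $\Gamma$ and so do not feel the potential. On $\Z^d$, Hislop, Kirsch and Krishna \cite{HKK} used bounded solutions vanishing on $\Gamma$ to prove that high moments of the position operator grow in time. Such growth does not determine the spectral type. For $\Gamma=\Z^d$ and the uniform distribution, two recent preprints of OpenAI give absolutely continuous spectrum at small disorder if $d\ge3$ \cite{O1}, and pure point spectrum at every disorder if $d=2$ \cite{O2}, as predicted by scaling theory \cite{AALR}.

From now on
\begin{equation}\label{setting}
d=2,\qquad\Gamma=2\Z^2,\qquad\omega_x\text{ has the density }\frac1{\pi(1+v^2)}.
\end{equation}
Then $\Z^2\setminus\Gamma$ is the Lieb lattice, and $\sigma(-\Delta_\Gamma)=[4-2\sqrt2,4+2\sqrt2]$. This spectrum is absolutely continuous apart from an eigenvalue at $4$.

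\begin{theorem}\label{main}
Assume \eqref{setting}, and let $I\subset(2,4)\cup(4,6)$ be a nondegenerate compact interval. There is $\lambda(I)<\infty$ such that for each $\lambda\ge\lambda(I)$, with probability one, $I\subset\sigma(H_{\omega,\lambda})$ and the spectrum of $H_{\omega,\lambda}$ in $I$ is purely absolutely continuous. Moreover, the spectral measure of each $\delta_x$, $x\in\Gamma$, is equivalent to Lebesgue measure on $I$.
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{secac}. It shows that the conjecture of Elgart and Sodin fails for $d=2$. Combining it with the fractional moment bounds of \cite[Theorem~1 and Section~4.1]{ES} and the Simon--Wolff criterion \cite{SW}, we get both phases for the same operator.

\begin{corollary}
Let $I$ be as in Theorem~\ref{main}, and let $I'$ be a compact interval disjoint from $[4-2\sqrt2,4+2\sqrt2]$. For each sufficiently large $\lambda$, with probability one, the spectrum of $H_{\omega,\lambda}$ is pure point in $I'$ and purely absolutely continuous in $I$.
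\end{corollary}

The subspace $\ell^2(\Gamma)$ is cyclic for $H_{\omega,\lambda}$ (see Section~\ref{secac}). Thus, in contrast with \cite{KK}, no invariant subspace avoids the potential. We know of no earlier proof of absolutely continuous spectrum for an ergodic Schr\"odinger operator on $\Z^2$ with independent random potentials on a set of positive density.

\begin{remark}
Our proof uses the Cauchy distribution in an essential way, so it does not cover the bounded potentials of \cite{EK}. It gives no information for energies in $[E_\Gamma,2]$, and it does not address the conjecture for $d\ge3$.
\end{remark}

\subsection{L\'evy flights and decimation}
The waves $\sin(\pi x_1/2)e^{ikx_2}$ vanish on $\Gamma$, and their energies fill $[2,6]$. A Bloch wave whose quasimomentum is at distance $q$ from one of them travels a distance of order $\lambda q^{-2}$ before it is scattered. This is a lattice form of the Borrmann effect in X-ray diffraction. It produces L\'evy flights of index $\frac32$ along both axes, and such flights are transient in the plane. Superdiffusion caused by unscattered waves has been predicted in the physics literature for related models \cite{G,WRF,HWRF}, and \cite{G} argues that it survives weak localization corrections. Our task is to control interference at all scales.

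Averaging over a Cauchy variable replaces it by an imaginary constant \cite{Ll}, that is, by an absorbing site. We start with all sites absorbing and reveal their true potentials one by one. The remaining absorbing sites carry a unitary scattering matrix, and the squared moduli of its entries are the conductances of an electrical network. We construct arbitrarily sparse sets of absorbing sites that still conduct (Theorem~\ref{survival}). There are three main steps.
\begin{enumerate}[(i)]
\item An entrywise $\ell^p$ norm of the scattering matrix, with $p$ slightly larger than $2$, decreases on average whenever a site is revealed (Lemma~\ref{renyi}). This holds without any smallness assumption, and it lets us dispose of resonant sites.
\item If the entries are small, revealing most sites transports intensity as a random walk would (Section~\ref{secwalk}).
\item The long conductances given by the L\'evy flights persist (Lemma~\ref{links}). They force the walk to spread, and this keeps the entries small.
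\end{enumerate}

Replacing artificial damping by the true potential in stages, and reading the Ward identity as an electrical network, are also central to \cite{O1}; see \cite{BDH} for related estimates. That proof relies on the transience of diffusion for $d\ge3$, and we use none of its results. The use of long bonds scale by scale goes back to Newman and Schulman \cite{NS} in percolation and to Levitov \cite{Le} in localization theory. Random elimination in classical networks was analyzed with martingales in \cite{KS}.

Constants $C,c>0$ may depend on $I$, but not on $E\in I$, $\lambda$, the scale, or the volume. We always take $\lambda$ large, and write $\eta=1/\lambda$. Norms without a subscript are $\ell^2$ norms or operator norms.

\section{The averaged Green's function}\label{secK}

Multiplication by $(-1)^{x_1+x_2}$ maps $H_{\omega,\lambda}$ to $8-H_{-\omega,\lambda}$, so we may assume $I\subset(4,6)$. We fix $E\in I$ and set $e=E-4$. We identify $\Gamma$ with $\Z^2$. The restriction of $(-\Delta-z)^{-1}$ to $\Gamma$ is the convolution with symbol
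\[
\tfrac14\sum_{\pm,\pm}\bigl(4-z\pm2\cos\tfrac{p_1}2\pm2\cos\tfrac{p_2}2\bigr)^{-1}.
\]
We shift $p$ by $(\pi,\pi)$, which only conjugates by a diagonal matrix of signs. With $a(q)=2-2\cos q$, the symbol at $z=E$ becomes
\[
g(p)=\frac{e\tau}{\tau^2-Q},\qquad\tau=a(p_1)+a(p_2)-e^2,\qquad Q=4a(p_1)a(p_2).
\]
The Green's function on $\Gamma$ for the potential $-i\lambda\one_\Gamma$ has the symbol
\begin{equation}\label{Gbar}
\frac1{g^{-1}-i\lambda}=i\eta+\eta^2\widehat K,\qquad\widehat K=\frac1{g+i\eta}.
\end{equation}
Let $K(x)$, $x\in\Z^2$, be the Fourier coefficients of $\widehat K$. They are symmetric in $x_1,x_2$.

\begin{proposition}\label{kernel}
\begin{enumerate}[(i)]
\item We have $\abs{K(0)}\le C$, $\Im K(0)\le-c$, $\abs{K(x)}\le C\log\lambda$, and $\sum_x\abs{K(x)}^4\le\lambda^{1-c}$.
\item For $\ell\ge\lambda$ we have $\eta\sum_x\abs{K(x)}^2\min\{1,\abs x^2/\ell^2\}\le C(\lambda/\ell)^{3/2}$.
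\item Fix $\alpha>0$. Let $\lambda\ge\lambda(I,\alpha)$, $R\ge\lambda^{1+\alpha}$, and $R^\perp\asymp\sqrt{\lambda R}/\log R$. Then
\[
\abs{K(x)}^2\ge(\log R)^{-9}\lambda^2R^{-3}
\]
for all but a fraction $C/\log R$ of the points with $\abs{x_1}\le R^\perp$, $\abs{x_2}\le R$.
\end{enumerate}
\end{proposition}

\begin{proof}
After multiplying $K$ and $\eta$ by constants we have
\[
\widehat K=\frac{\tau^2-Q}{\tau+i\eta(\tau^2-Q)}.
\]
The denominator has modulus at least $c(\abs\tau+\eta Q)$, and $\abs{\nabla Q}\le C\sqrt Q$. Hence
\begin{equation}\label{Kbounds}
\abs{\widehat K}\le C+\frac{CQ}{\abs\tau+\eta Q}\le\frac C{\abs\tau+\eta},\qquad
\abs{\nabla\widehat K}\le C+\frac{CQ}{(\abs\tau+\eta Q)^2}.
\end{equation}
Since $0<e^2<4$, the level curves of $\tau$ near $\tau=0$ are smooth, with nonvanishing curvature. On each of them the set $\{Q\le\nu\}$ has length at most $C\sqrt\nu$.

(i) The logarithmic bound follows from \eqref{Kbounds}. We have $-\Im\widehat K=\eta\abs{\widehat K}^2$, and $\abs{\widehat K}\ge c\lambda$ on $\{\abs\tau\le\eta,\,Q\ge c\}$, so $\Im K(0)\le-c$. The bound on $\abs{K(0)}$ is proved with (iii).

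Since $\norm K_4^2=\norm{\widehat K*\widehat K}_{L^2}$, to estimate $\norm K_4$ we may replace $\widehat K$ by a pointwise majorant. We use $C+C\sum_ss^{-1}f(\tau/s)$, where $f$ is a smooth bump function and $s$ runs over the dyadic numbers in $[\eta,c]$. The Fourier coefficients of each term are $O((1+\abs x)^{-1/2})$ by curvature, and the sum of their squares is $O(\lambda)$. Splitting at $\abs x=\lambda^{1/2}$, we see that the sum of their fourth powers is $O(\lambda^{1/2})$. There are $O(\log\lambda)$ terms.

(ii) Let $\nu=\lambda\abs\xi\le1$. It suffices to prove
\[
\eta\int\abs{\widehat K(p+\xi)-\widehat K(p)}^2\,\dd p\le C\nu^{3/2}
\]
and to average over $\abs\xi\le1/\ell$. Let $\Omega=\{Q\le\nu,\abs\tau\le\abs\xi\}$. If the segment $[p,p+\xi]$ meets $\Omega$, then its endpoints lie in $\{Q\le C\nu,\abs\tau\le C\abs\xi\}$. By \eqref{Kbounds}, the integral of $\eta\abs{\widehat K}^2$ over this set is at most $C\nu^{3/2}$. The other $p$ contribute at most
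\[
\eta\abs\xi^2\int_{\Omega^c}\abs{\nabla\widehat K}^2\le C\eta\abs\xi^2\Bigl(1+\frac{\nu^{5/2}}{\abs\xi^3}+\sum_{\text{dyadic }s\ge\nu}\frac{s^{5/2}}{(\eta s)^3}\Bigr)\le C\nu^{3/2}.
\]

(iii) Write $p_1=q$, $a=a(q)$, $e'=e^2-a$, so that $Q=4a(\tau+e')$. As a function of $\tau$, $\widehat K$ has one pole of size about $\lambda$, and a second pole
\[
\tau_1=4i\eta ae'(1+O(\eta))\quad\text{with residue}\quad c_1=-4ae'(1+O(\eta)).
\]
The error terms are analytic in $a$. By the maximum principle, $\widehat K-c_1/(\tau-\tau_1)$ is analytic and uniformly bounded in a fixed complex neighborhood of the torus. Integrating in $p_2$, we get for $n\ge0$
\begin{equation}\label{Kformula}
K(m,\pm n)=\int_{-\pi}^\pi\frac{ic_1(q)}{2\sin k(q)}\,e^{iqm+ink(q)}\,\frac{\dd q}{2\pi}+O(e^{-cn}),
\end{equation}
where $a(k(q))=e'+\tau_1$ and $\Im k\ge0$. The integrand is bounded by
\[
C\abs{e'}^{1/2}\exp(-cra\abs{e'}^{1/2}),\qquad r=\eta n.
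\]
In particular $\abs{K(0)}\le C$.

We may assume $R/\log R\le n\le R$ and $R^\perp/\log R\le\abs m\le R^\perp$. We split \eqref{Kformula} with a fixed smooth cutoff to a small neighborhood of $q=0$. The zeros of $e'$ are simple. So, by Plancherel's theorem, the part away from $0$ has squared $\ell^2$ norm in $m$ at most $Cr^{-4}$.

Near $0$ we have $k(q)=k_0(q)+i\eta q^2k_1(q)$. Here $a(k_0)=e'$, $k_0''\le-c$, $\Re k_1\ge c$, and all derivatives are uniformly bounded. After the substitution $q=u/\sqrt r$, this part has the modulus of
\[
r^{-3/2}\int e^{i\phi(u)/\eta}u^2b(u)\,\dd u,\qquad\phi(u)=\mu u+rk_0(u/\sqrt r),\quad\mu=m\sqrt{\eta/n}.
\]
The function $b$ is uniformly Schwartz, $\abs{b(0)}\ge c$, and $\phi''\asymp-1$. The higher derivatives of $\phi$ are $O(r^{-1/2})$. Also
\[
c(\log R)^{-2}\le\abs\mu\le C(\log R)^{-1/2},
\]
so the critical point $u_*\asymp\mu$ is small. The stationary phase expansion with two terms \cite[Theorem~7.7.5]{H} shows that the integral has modulus comparable to
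\[
\eta^{1/2}\bigl|u_*^2+i\eta/\phi''(u_*)+o(\eta)\bigr|\ge c\eta^{1/2}\mu^2 .
\]
So this part of \eqref{Kformula} is at least $c(\log R)^{-4}\eta^{1/2}r^{-3/2}$. The other part exceeds half of this for at most $C\lambda(\log R)^8/r\le R^\perp/\log R$ values of $m$. Since $r\le\eta R$, (iii) follows.
\end{proof}

\section{Networks of open sites}

In this section we introduce the scattering matrix and its supermartingales, and we select the sites to be decimated.

\subsection{The scattering matrix}
A \emph{configuration} is a map $w$ from $\Z^2$ to the closed upper half-plane which equals $i\lambda$ outside a finite square $\La$. It represents the potential $-w$. A site $x$ is \emph{open} if $\Im w_x>0$, and \emph{closed} otherwise. Let $G=(g^{-1}-w)^{-1}$, a finite rank perturbation of \eqref{Gbar}. Since $G-G^*=2iG(\Im w)G^*$, the matrix
\[
S=1+2i\sqrt{\Im w}\;G\sqrt{\Im w},
\]
indexed by the open sites, is symmetric and unitary. We set
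\[
T_{xy}=\abs{S_{xy}}^2\ \ (x\ne y),\qquad T_{xx}=0,\qquad t_x=\sum_yT_{xy}=1-\abs{S_{xx}}^2 .
\]
The dependence on a single coordinate is
\begin{equation}\label{rankone}
G_{xy}=G^\gamma_{xy}+\frac{c_xc_y}{\Sigma_\gamma-w_\gamma},\qquad-\Im\Sigma_\gamma=\sum_{x\ne\gamma}\abs{c_x}^2\Im w_x,
\end{equation}
where $G^\gamma$, $c$, $\Sigma_\gamma$ do not depend on $w_\gamma$, $G^\gamma_{\gamma y}=0$, and $c_\gamma=1$.

We attach to each site an independent planar Brownian motion started at $i\lambda$, and let $-\lambda\omega_x$ be the point where it hits $\R$. These $\omega_x$ have the law \eqref{setting}. A \emph{move} at $\gamma$ lets $w_\gamma$ follow its Brownian motion until it hits a prescribed closed set containing $\R$. If this set is $\R$, the move \emph{closes} $\gamma$. The only other set we use is the union of $\R$ and a circle. The matrices above then exist almost surely, since their denominators are nonzero polynomials in $w$.

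A random configuration is \emph{admissible} if it is reached from $w\equiv i\lambda$ by moves in $\La$, each chosen using only the outcomes of earlier moves and independent auxiliary randomness. The result of a given collection of moves does not depend on their order. We write $\dd X$ for the change of a quantity $X$.

\begin{lemma}\label{moves}
\begin{enumerate}[(i)]
\item Under moves at sites other than $x,y$, the entry $S_{xy}$ is a martingale, and $\min\{u,-\log\abs{S_{xy}}\}$ is a supermartingale for each $u\in\R$.
\item If the sites of a set $U\not\ni y$ are moved, then $\E\sum_{x\notin U}\abs{\dd S_{xy}}^2\le\sum_{x\in U}T_{xy}$.
\item Closing $\gamma$ gives
\begin{equation}\label{closing}
\dd S_{xy}=\zeta S_{x\gamma}S_{\gamma y},\qquad\E\zeta=\E\zeta^2=0,\quad\E\abs\zeta^2=t_\gamma^{-1},\quad\abs\zeta\le(1-\abs{S_{\gamma\gamma}})^{-1}.
\end{equation}
\item Let $D\subset\La$ be nonrandom, let $\ell\ge\lambda$, and let $D^\ell$ be the $\ell$-neighborhood of $D$. Every admissible configuration satisfies
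\begin{equation}\label{tail}
\E\sum_{x\in D}\sum_yT_{xy}\min\{1,\abs{x-y}^2/\ell^2\}\le C\eta\abs{D^\ell}(\lambda/\ell)^{3/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{rankone}, $S_{xy}$ is a bounded analytic function of $w_\gamma$. This gives (i). Part (ii) follows, because the column $y$ remains a unit vector.

Suppose $w=w_\gamma$ is replaced by $v\in\R$. Then \eqref{rankone} gives the formula for $\dd S$ with
\[
\zeta=\frac\vartheta{1-\vartheta S_{\gamma\gamma}},\qquad\vartheta=\frac{v-w}{v-\bar w},\qquad S_{\gamma\gamma}=\frac{\Sigma_\gamma-\bar w}{\Sigma_\gamma-w}.
\]
As $\vartheta$ is uniform on the unit circle, we get (iii).

For (iv), let $f$ be real and finitely supported, and let $\mathcal E(f)=\sum T_{xy}(f_x-f_y)^2$. Set $a_x=\abs{c_x}^2\Im w_x$ for $x\ne\gamma$. The function $(\Im w_\gamma-\Im\Sigma_\gamma)\abs{\Sigma_\gamma-w_\gamma}^{-2}$ is harmonic in $w_\gamma$. So \eqref{rankone} yields
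\begin{align*}
\tfrac14\abs{\Sigma_\gamma-w_\gamma}^4\,\partial_{w_\gamma}\partial_{\bar w_\gamma}\mathcal E(f)&=\sum_{x,y}a_xa_y(f_x-f_y)^2-2\sum_ya_y\sum_xa_x(f_x-f_\gamma)^2\\
&=-2\Bigl(\sum_xa_x(f_x-f_\gamma)\Bigr)^2 .
\end{align*}
Thus $\mathcal E(f)$ is a supermartingale. The functions $f^z_x=(1-\abs{x-z}/\ell)_+$ satisfy
\begin{equation}\label{tent}
\sum_{z:\abs{z-x}\le\ell}(f^z_x-f^z_y)^2\asymp\sum_z(f^z_x-f^z_y)^2\asymp\ell^2\min\{1,\abs{x-y}^2/\ell^2\}.
\end{equation}
Initially $T_{xy}=4\eta^2\abs{K(x-y)}^2$. We sum $\mathcal E(f^z)$ over $z\in D^\ell$ and use Proposition~\ref{kernel}(ii).
\end{proof}

\subsection{A supermartingale for large entries}
Let $P$ be the set of open sites in $\La$. For $x\in P$ and $\theta>0$ we define
\[
O_x^\theta=\sum_{y\in P}T_{xy}^{1+\theta},\qquad\Psi_x^\theta=O_x^\theta+20\theta\varphi(S_{xx}),\qquad\Psi^\theta=\sum_{x\in P}\Psi_x^\theta,
\]
where $\varphi(z)=(\abs z-\frac14)_+^2$.

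\begin{lemma}\label{renyi}
There are absolute constants $C_1\ge2$ and $\eps_1>0$ such that the following holds for $0<\theta\le\theta_*=1/(2C_1)$. When any $\gamma\in P$ is closed,
\begin{gather}
\E\,\dd\Psi^\theta\le-(1-C_1\theta)O^\theta_\gamma-10\theta\varphi(S_{\gamma\gamma})\le-\tfrac12\Psi_\gamma^\theta,\label{ren1}\\
\E\,\dd\sum_{x\in P}\abs{S_{xx}}^2\le-\abs{S_{\gamma\gamma}}^2+2\Psi_\gamma^\theta.\label{ren2}
\end{gather}
If in addition $\abs{S_{\gamma\gamma}}\le\frac14$ and $\sum_{y\in P}T_{\gamma y}\one\{T_{\gamma y}>b\}\le\eps_1$, where $b\le1$, then
\begin{equation}\label{ren3}
\E\,\dd\Psi^\theta\le-\tfrac32\Psi_\gamma^\theta+Cb^\theta .
\end{equation}
\end{lemma}

\begin{proof}
Write $t=t_\gamma$, $O=O_\gamma^\theta$, and $m_x=T_{x\gamma}/t$ for $x\in P$. Then $\norm m_1\le1$. By \eqref{closing}, $\dd S_{xy}$ has mean zero, variance $tm_xm_y$, and modulus at most $2\sqrt{m_xm_y}$. Taylor's formula for $\abs z^{2+2\theta}$ and for $\varphi$ gives
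\[
\E\,\dd T_{xy}^{1+\theta}\le(1+C\theta)\,t\,m_xm_yX_{xy}^\theta,\qquad\E\,\dd\varphi(S_{xx})\le tm_x^2,
\]
where $X_{xy}=\frac12(T_{xy}+m_xm_y)$. The matrix $X$ is symmetric and substochastic, so $\norm X\le1$. Let $r=2/(2-\theta)$ and $J=\sum m_x^{1+\theta}\le1$. Two applications of H\"older's inequality give
\begin{equation}\label{holder}
\sum_{x,y}m_xm_yX_{xy}^\theta\le\langle m^{r/2},Xm^{r/2}\rangle^\theta\norm m_r^{2r(1-\theta)}\le\norm m_r^2\le\norm m_1^{1-\theta}J .
\end{equation}
Both the row and the column of $\gamma$ are removed. Therefore
\begin{equation}\label{ren0}
\E\,\dd\Psi^\theta\le-2O-20\theta\varphi(S_{\gamma\gamma})+(1+C\theta)t\norm m_r^2+20\theta t\norm m^2 .
\end{equation}
We have $\norm m^2\le J$ and $O=t^{1+\theta}J$. If $t\ge\frac12$, then $tJ\le(1+\theta)O$. If $t<\frac12$, then $tJ\le O+\theta$ and $\varphi(S_{\gamma\gamma})\ge\frac15$. This proves \eqref{ren1}. It also gives $t\norm m^2\le2\Psi_\gamma^\theta$, which is \eqref{ren2}.

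For \eqref{ren3}, split $m$ according to whether $T_{x\gamma}>b$, and apply the last inequality of \eqref{holder} to each part. We get $\norm m^2\le\norm m_r^2\le C\eps_1^{1/2}O+Cb^\theta$. Now use \eqref{ren0}.
\end{proof}

\subsection{Selection of ports}
Let $\Sigma^0$ be the value of $\Sigma_x$ for $w\equiv i\lambda$. By \eqref{Gbar}, $\Sigma^0=K(0)+O(\eta)$. Hence $w_*=\overline{\Sigma^0}$ stays in a compact subset of the open upper half-plane. We move each site of $\La$ until it hits either $\R$ or the circle $\abs{w-w_*}=\eta$. The sites that stop on the circle are called \emph{ports}, and they form the set $P_0$. Sites are ports independently, with probability
\[
p\asymp\eta/\log\lambda,
\]
as one sees from the Green's function of the half-plane.

\begin{lemma}\label{start}
There is $c_0>0$ such that this configuration satisfies
\[
\E\Psi^{\theta_*}+\E\sum_{x\in P_0}\abs{S_{xx}}^2\le\lambda^{-c_0}p\abs\La .
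\]
Moreover, if only $x$ and $y$ have moved and both are ports, then
\[
T_{xy}\ge(\log\lambda)^{-5}\abs{K(x-y)}^2 .
\]
\end{lemma}

\begin{proof}
Let $b_x=(w_x-\Sigma^0)^{-1}$ and $\varpi_x=\abs{b_x}^2\Im w_x$. Then $b_x$ is bounded, $\varpi_x\asymp\eta$ before $x$ moves, and $\varpi_x\asymp1$ at a port. Set
\[
\cK=b^{-1}Gb^{-1}+b^{-1}=\bigl(b-(g^{-1}-\Sigma^0)^{-1}\bigr)^{-1}.
\]
Initially $\cK_{xx}=0$, and $\abs{\cK_{xy}}\asymp\abs{K(x-y)}$ for $x\ne y$. In general we have $T_{xy}=4\varpi_x\varpi_y\abs{\cK_{xy}}^2$ for $x\ne y$, and $\Sigma_x=\Sigma^0-\cK_{xx}/(1-b_x\cK_{xx})$. So \eqref{rankone} gives
\begin{equation}\label{ward}
\frac{t_x}{4\varpi_x}=\sum_{y\ne x}\varpi_y\abs{\cK_{xy}}^2=\abs{1-b_x\cK_{xx}}^2\abs{\Im\Sigma_x}\le C(1+\abs{\cK_{xx}}^2).
\end{equation}
A move at $\gamma$ gives
\[
\dd\cK_{xy}=-\xi\cK_{x\gamma}\cK_{\gamma y},\qquad\xi=\frac{\dd b_\gamma}{1+\cK_{\gamma\gamma}\dd b_\gamma}.
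\]
Moving $x$ and $y$ first therefore divides $\cK_{xy}$ by $1-\cK_{xy}^2\dd b_x\dd b_y=O(\log^2\lambda)$. This proves the last assertion. If $\cK_{\gamma\gamma}$ is small, then $\xi$ is bounded and analytic in $w_\gamma$. In that case $\E\xi=0$ and $\E\abs\xi^2\le C\E\abs{\lambda\omega_\gamma+\Sigma^0}^{-2}\le C\eta$.

We perform the moves at independent exponential times of rate one, subject to the following rule. Let $U$ be the set of open sites of $\La$ that are not frozen, and let
\[
I_x=\abs{\cK_{xx}}^2+\sum_{y\in U\setminus\{x\}}\varpi_y\abs{\cK_{xy}}^4,\qquad\cI=\sum_{x\in U}\varpi_xI_x .
\]
As long as some $x\in U$ has $I_x$ larger than a small fixed constant, we freeze one such site. Frozen sites do not move. By Proposition~\ref{kernel}(i), initially $\cI\le C\lambda^{-c}\eta\abs\La$.

When $\gamma$ moves, the entries $\cK_{x\gamma}$ at most double, and the new $\varpi_\gamma$ has mean at most $Cp\le C\eta$. By Taylor's formula, the drift of $\cI$ due to moves is thus at most
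\[
C\cI+C\sum_{\gamma,x,y\in U\text{ distinct}}\varpi_\gamma\varpi_x\varpi_y\bigl(\abs{\cK_{xy}\cK_{x\gamma}\cK_{y\gamma}}^2+\abs{\cK_{x\gamma}\cK_{y\gamma}}^4\bigr)\le C\cI .
\]
Here we used $2\abs{\cK_{xy}\cK_{x\gamma}}^2\le\abs{\cK_{xy}}^4+\abs{\cK_{x\gamma}}^4$, \eqref{ward}, and $I_\gamma\le1$.

Freezing $x$ lowers $\cI$ by at least $\varpi_xI_x\ge c(\varpi_x+t_x)$, by \eqref{ward}. Afterwards $t_x$ is a supermartingale. We stop at time $c'\log\lambda$, with $c'$ small. Let $V$ consist of the sites of $\La$ that are frozen or have not moved. Gronwall's inequality gives
\[
\E\,\cI+\E\sum_{x\in V}(\varpi_x+t_x)\le\lambda^{-c}p\abs\La .
\]
Let $P'$ be the set of unfrozen ports at this time. Then
\[
\sum_{x,y\in P'}T_{xy}^2+\sum_{x\in P'}\abs{S_{xx}}^2\le C\cI+C\eta^2\abs{P'}.
\]
Now we perform the remaining moves. We have $\E\abs{P_0\setminus P'}\le C\E\sum_V\varpi_x$. By Lemma~\ref{moves}(ii), $\E\sum_{x,y\in P'}\abs{\dd S_{xy}}^2\le\E\sum_Vt_x$. The lemma follows from these bounds and the inequality $\sum T^{1+\theta}\le(\sum T)^{1-\theta}(\sum T^2)^\theta$.
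\end{proof}

\section{Comparison with a random walk}\label{secwalk}

A finite set $B$ of open sites is \emph{$\kappa$-regular} if $\abs{S_{xx}}\le\frac13$ and $\abs{S_{xy}}\le\kappa$ for all $x\ne y$ in $B$. Let
\[
h_{B,n}=\bigl(1+n(t-T)|_{\ell^2(B)}\bigr)^{-1}.
\]
This matrix is symmetric and substochastic. It is the transition kernel of the walk with jump rates $T_{xy}$, killed when it leaves $B$ and stopped at an exponential time of mean $n$.

To \emph{decimate $B$ by the factor $A$} means to close its sites at independent exponential times of rate one, up to time $\log A$. We denote by $Z$ the set of surviving sites, and we mark final values by a prime. A vector $\chi\in\ell^2(B)$ is \emph{transported} by the rule $\dd\chi_x=\zeta S_{x\gamma}\chi_\gamma$. By \eqref{closing}, the columns of $S$ obey this rule.

In this section we fix $D<\infty$ and assume that
\begin{equation}\label{hyp}
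B\text{ is $\kappa$-regular},\qquad\abs B\le\kappa^{-D},\qquad2\le A\le\kappa^{-\delta_0},
\end{equation}
where $\delta_0=\delta_0(D)>0$ is sufficiently small.

\subsection{Transport of intensity}

\begin{lemma}\label{compare}
Assume \eqref{hyp}, and let $M_x=\abs{\chi_x}^2\le b$ for $x\in B$.
\begin{enumerate}[(i)]
\item There is an event $\mathcal G$ with $\P(\mathcal G)\ge1-\kappa$ such that for $0<\theta\le\frac14$
\[
\E\,\one_{\mathcal G}\sum_{x\in Z}\abs{\chi'_x}^{2+2\theta}\le CA^\theta\sum_x(h_{B,2A-2}M)_x^{1+\theta}+C(\sqrt\kappa\,b)^\theta\norm M_1 .
\]
\item There are numbers $p_x\ge0$ with $\sum_xp_x\le\kappa^{1/5}\abs B$ and the following property. If $y=(h_{B,A-1}M)_x\ge\kappa^{1/8}b$ and $1\le U\le A$, then
\[
\P\bigl\{\abs{\chi_x}^2<Ay/U\text{ at all times}\bigm|x\in Z\bigr\}\le C/U+p_x .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
At time $s$, sums and norms refer to the sites of $B$ that are still open. We write $M(s)=\abs{\chi(s)}^2$. By \eqref{closing}, $\norm{M(s)}_1$ is a supermartingale.

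\emph{Step 1: a stopping time.} For $y\in B$, the vector $\chi^y=S\delta_y-S_{yy}(0)\delta_y$ is transported as long as $y$ is open. Let $\tau$ be the first time at which $\norm{\chi^y}_\infty>\sqrt\kappa$ for some open $y$, or $\norm M_\infty>\kappa^{-1/4}b$. Before $\tau$ we have
\[
T_{xy}\le\kappa,\qquad\abs\zeta\le2,\qquad t_x=t_x(0)+O(\sqrt\kappa).
\]
For any transported vector and any integer $q\ge1$, closing $\gamma$ before $\tau$ gives
\[
\E\,\dd\abs{\chi_x}^{2q}\le C_qT_{x\gamma}(\abs{\chi_x}^{2q}+\abs{\chi_\gamma}^{2q}).
\]
So the stopped process $e^{-2C_qs}\norm\chi_{2q}^{2q}$ is a supermartingale. We take $q\ge8D+8$, and then $\delta_0$ small. The event $\mathcal G=\{\tau>\log A\}$ then has probability at least $1-\kappa$. Expectations in Steps 2 and 3 are restricted to times before $\tau$.

\emph{Step 2: the size of the jumps.} Let $Q_{xy}(s)=T_{xy}(s)/t_y(0)$, so $\norm Q\le2$. Let $\dd_\gamma$ denote the change caused by closing $\gamma$, and let $S^\circ$ be the off-diagonal part of $S$, so $\norm{S^\circ}\le2$. For $x\ne z$,
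\begin{align*}
\dd_\gamma T_{xz}&=2\Re(\zeta\bar S_{xz}S_{x\gamma}S_{\gamma z})+\abs\zeta^2T_{x\gamma}T_{\gamma z},\\
\dd_\gamma M_z&=2\Re(\zeta\bar\chi_zS_{z\gamma}\chi_\gamma)+\abs\zeta^2T_{z\gamma}M_\gamma .
\end{align*}
We claim that for every vector $f$
\begin{gather}
\sum_\gamma\bigl(\norm{Q_{\cdot\gamma}f_\gamma}^2+\norm{\dd_\gamma Q\,f}^2\bigr)\le C\kappa\norm f^2,\label{jump1}\\
\sum_\gamma\bigl(\norm{Q\,\dd_\gamma M}^2+\norm{\dd_\gamma Q\,\dd_\gamma M}^2\bigr)+\Bigl\lVert\sum_\gamma\E\,\dd_\gamma Q\,\dd_\gamma M\Bigr\rVert^2\le C\kappa\norm M_\infty\norm M_1 .\label{jump2}
\end{gather}
We omit the bounded factors $1/t$, which play no role in these estimates.

In \eqref{jump1}, the part linear in $\zeta$ is bounded by a constant times
\[
\sum_{\gamma,x}T_{x\gamma}\Bigl|\sum_z\bar S^\circ_{xz}S^\circ_{\gamma z}f_z\Bigr|^2\le4\kappa\sum_{\gamma,z}T_{\gamma z}\abs{f_z}^2 .
\]
The other parts are bounded using $\sum_xT_{x\gamma}^2\le\kappa$.

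In the first term of \eqref{jump2}, the linear part is bounded by a constant times
\[
\norm M_\infty\sum_{x,\gamma}\Bigl|\sum_zT_{xz}\bar\chi_zS^\circ_{z\gamma}\Bigr|^2\le4\norm M_\infty\sum_{x,z}T_{xz}^2M_z .
\]
For the quadratic part we use $(T^2)_{x\gamma}\le\kappa$. For the second term we use $\norm{\dd_\gamma Q}\le C\kappa$ and $\sum_\gamma\norm{\dd_\gamma M}^2\le C\norm M_\infty\norm M_1$.

In the last term, since $\E\zeta^2=0$, the product of the two linear parts has the $x$-component $2\Re\langle u^x,Tu^x\rangle$, where $u^x_z=S^\circ_{xz}\bar\chi_z$. We have $\norm{u^x}^2\le\norm M_\infty$ and
\[
\sum_x\norm{Tu^x}^2\le4\sum_{\gamma,z}T_{\gamma z}^2M_z\le4\kappa\norm M_1 .
\]
The $x$-components of the other three products are bounded by constants times $\sqrt\kappa\,(T(M^2))_x^{1/2}$, $\sqrt\kappa\,\norm\chi_\infty(T\abs\chi)_x$, and $\kappa(TM)_x$. This proves the claim.

\emph{Step 3: the mean evolution.} Let $Q_0=Q(0)$ and $a_s=1-e^{-s}$. On all of $B$ we define
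\[
m(s)=(1-a_sQ_0)^{-1}M(0),\quad\text{so that}\quad(1-a_sQ_0)\dot m(s)=e^{-s}Q_0m(s).
\]
The matrix $t^{-1/2}Q_0t^{1/2}$ is a symmetric contraction. Hence $\norm m^2+\norm{\dot m}^2\le A^Cb\norm{M(0)}_1$.

Fix $s$, and let
\[
f(r)=\dot m(s)+e^{r-s}\bigl(m(s)-\dot m(s)\bigr),\qquad v(r)=Q(r)f(r)-\dot m(s).
\]
Then $v(0)=0$. Since $\E\,\dd_\gamma T_{xz}=T_{x\gamma}T_{\gamma z}/t_\gamma$ for $x\ne z$, the drift of $v$ is
\[
Q(Qf-f+\dot f)=Qv,
\]
up to an error of norm $C\sqrt\kappa\norm f$. By \eqref{jump1} and Gronwall's inequality,
\begin{equation}\label{first}
\E\norm{Q(s)m(s)-\dot m(s)}^2\le\kappa A^Cb\norm{M(0)}_1 .
\end{equation}

Next let $\varrho=Q(M-m)$, so $\varrho(0)=0$. The drift of $\varrho$ is
\[
(2Q-1)\varrho+Q(Qm-\dot m)+\sum_\gamma\E\,\dd_\gamma Q\,\dd_\gamma M,
\]
up to an error of norm $C\sqrt\kappa(\norm M+\norm m)$. By \eqref{jump1}, \eqref{jump2}, \eqref{first}, and Gronwall's inequality, $\E\norm\varrho^2\le\kappa^{3/4}A^Cb\norm{M(0)}_1$. The same bound then holds for $QM-\dot m$.

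\emph{Step 4: conclusion.} Let $\bar s=\min\{\tau,\log A\}$. Conditionally on $x\in Z$, the process $\chi_x$ stopped at $\bar s$ is a martingale. Its squared jumps are at most $4\kappa^{3/4}b$. Let $V_x$ be $M_x(0)$ plus its predictable quadratic variation, that is,
\[
V_x=M_x(0)+\int_0^{\bar s}\sum_\gamma T_{x\gamma}M_\gamma t_\gamma^{-1}\,\dd s .
\]
By Step 3, the errors $e_x=V_x-m_x(\bar s)$ satisfy
\begin{equation}\label{QV}
\E\sum_{x\in Z}e_x^2\le\sqrt\kappa\,b\norm{M(0)}_1,\qquad\text{and also}\quad\E\sum_{x\in Z}V_x\le\norm{M(0)}_1 .
\end{equation}
The function $m$ is increasing. In terms of the initial data,
\[
m(\log A)=At\bigl(t+(A-1)(t-T)\bigr)^{-1}M .
\]
Since $\frac12\le t\le1$, we have pointwise
\begin{equation}\label{mh}
\tfrac12A\,h_{B,A-1}M\le m(\log A)\le2A\,h_{B,2A-2}M .
\end{equation}

By Burkholder's inequality \cite[Theorem~21.1]{B}, the conditional moment of order $2+2\theta$ of $\chi_x(\bar s)$ is at most the conditional expectation of $CV_x^{1+\theta}+C(\kappa^{3/4}b)^\theta V_x$. Also
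\[
V_x^{1+\theta}\le(2m_x)^{1+\theta}+V_x^{1-\theta}\abs{2e_x}^{2\theta}.
\]
We multiply by $\P\{x\in Z\}=1/A$, sum over $x$, and use H\"older's inequality, \eqref{QV}, and \eqref{mh}. This gives (i).

For (ii), let $p_x$ be the conditional probability that $\mathcal G$ fails or $\abs{e_x}>\kappa^{1/8}b/4$. The bound on $\sum p_x$ follows from \eqref{QV}. Outside this event $V_x\ge Ay/4$. We may assume $M_x(0)<Ay/U$. If we also stop when $\abs{\chi_x}^2\ge Ay/U$, then the stopped $V_x$ has mean at most $4Ay/U$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Lower bounds on conductances}
For $u\ge1$ and $W,Y\ge0$ let
\[
\Phi(W,Y)=W\min\{u,\log(W/Y)\},\qquad\Phi(0,Y)=0 .
\]
This measures how far $Y$ falls short of the weight $W$. We note that
\begin{equation}\label{Phi}
\Phi(W,Y)\ge-Y,\qquad\Phi(W',Y)\le\Phi(W,Y)_+\le\Phi(W,Y)+Y\quad\text{if }W'\le W .
\end{equation}

\begin{lemma}\label{gain}
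Assume \eqref{hyp}. Let $y\notin B$ be open, and let $Y_z=T_{zy}/T_*$ and $0\le W_z\le\bar W$ for $z\in B$. Suppose that $2u\le U\le A$ and that $T_*,\bar W,\kappa\ge e^{-U}$. Then, with $h=h_{B,A-1}$,
\[
\E\sum_{x\in Z}\Phi\bigl(A(hW)_x,Y'_x\bigr)\le\sum_{z\in B}\bigl(\Phi(W_z,Y_z)_++CW_z\log U\bigr)+\kappa^{1/10}\bar W\abs B .
\]
\end{lemma}

\begin{proof}
The left side equals $\sum_x(hW)_x\psi_x$, where
\[
\psi_x=\E\bigl[\min\{u,\log(A(hW)_x/Y'_x)\}\bigm|x\in Z\bigr]\le u .
\]
Run the walk that defines $h$ from $x$, and let $X$ be its endpoint. Call the path \emph{relevant} if it is not killed, $W_X\ge\kappa\bar W$, and $Y_X\ge e^{-u}W_X$. Its \emph{level} is the least power of two which bounds $Y$ along the path. Relevant paths have at most $CU$ levels. For each of these levels $b$ let $B_b=\{z\in B:Y_z\le b\}$ and
\[
w_b=\E_x[W_X;\text{relevant, level }b],\qquad y_b=(h_{B_b,A-1}Y)_x .
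\]
Then $y_b\ge\E_x[Y_X;\text{relevant, level }b]$. When the walk first reaches a site with $b/2<Y\le b$, it stops there with probability at least $1/A$. Hence $w_b\le2A\bar Wy_b/b$. The levels with $y_b<\kappa^{1/8}b$ therefore contribute at most $CU^2A\kappa^{1/8}\bar W$ to $(hW)_x\psi_x$.

For any other level, we decimate $B_b$ first and the rest of $B$ afterwards. We apply Lemma~\ref{compare}(ii) to $B_b$ and the column $y$. From the first time at which $Y_x\ge Ay_b/U$ we apply Lemma~\ref{moves}(i). This gives
\[
\psi_x\le\log_+\frac{U(hW)_x}{y_b}+C+Up_{x,b},\qquad\sum_xp_{x,b}\le\kappa^{1/5}\abs B .
\]
We multiply by $w_b$ and sum over $b$. Since $\sum_bw_b\le(hW)_x$, we have
\[
\sum_bw_b\log\bigl((hW)_x/w_b\bigr)\le C(hW)_x\log U .
\]
The function $w\log_+(w/y)$ is convex, homogeneous, and nonincreasing in $y$. So
\[
\sum_bw_b\log_+(w_b/y_b)\le\E_x[\Phi(W_X,Y_X)_+;\text{relevant}].
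\]
A path that is neither killed nor relevant contributes at most $uW_X$. This either equals $\Phi(W_X,Y_X)$ or is at most $U\kappa\bar W$. It remains to sum over $x$, using $\sum_xh(x,z)\le1$.
\end{proof}

\section{Decimation at all scales}

In this section we close most of the ports while keeping the rest conducting. Each site receives an independent \emph{ordinary clock}, a Poisson process of rate one started at time $\sigma_0=\log\lambda$. We use the times $\sigma_k=(1+\delta)^k\sigma_0$, where $\delta>0$ is fixed below, and we set $s_k=\sigma_k-\sigma_0$. Let $P_k^0$ be the set of ports whose ordinary clock has not rung by time $\sigma_k$. Sites of $\La$ belong to it independently, with probability $pe^{-s_k}$. We write
\[
N(\sigma)=p\abs\La e^{\sigma_0-\sigma},\qquad N_k=N(\sigma_k)=\E\abs{P_k^0}.
\]

\begin{theorem}\label{survival}
There is $\lambda(I)$ such that the following holds for $\lambda\ge\lambda(I)$ and $E\in I$. For every $k$ and every sufficiently large dyadic square $\La$, there is an admissible configuration, obtained by closing ports, whose open sites in $\La$ form a set $P_k\subset P_k^0$ with
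\[
\E\,\#\{x\in P_k:\abs{S_{xx}}\le\tfrac12\}\ge\tfrac14N_k .
\]
\end{theorem}

\subsection{The construction}
Let $\beta=\min\{c_0,\frac1{100}\}$ and $\eps=\beta\theta_*/6400$. We use \eqref{hyp} with $D=1/\eps$, and we fix $\delta=\eps\min\{\delta_0(D),1/C_1\}$. Set
\[
A_k=e^{\delta\sigma_k},\qquad\kappa_k=e^{-200\eps\sigma_k},\qquad\theta_k=\frac{\log\sigma_k}{\sigma_k},\qquad\ell_k=\lambda e^{2s_k/3}.
\]
Here $\ell_k$ is the typical range of a conductance at time $\sigma_k$. We also need the following lengths, each rounded to a power of two:
\[
\ell'_k\approx\ell_kA_k^\eps,\qquad R_k\approx\ell_kA_k^{2/3-2\eps},\qquad R_k^\perp\approx\frac{\sqrt{\lambda R_k}}{\log R_k},\qquad L_k\approx\ell_kA_k^{1.1}.
\]
Dyadic squares of side $L_k$ are called \emph{$k$-boxes}, and $L_{-1}=1$. A $\kappa_k$-regular subset of a $k$-box satisfies \eqref{hyp} with $A=A_k$. \emph{Phase $k$} is the time interval $[\sigma_k,\sigma_{k+1}]$, which has length $\log A_k$. We let $P_k$ be the set of open ports at its start.

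\emph{Closing rule.} During phase $k$ a port $x$ is \emph{flagged} whenever
\[
\abs{S_{xx}}>\tfrac14\qquad\text{or}\qquad\Psi_x^{\theta_k}>\sigma_k^{-\beta}.
\]
A port is closed when its ordinary clock rings. It also has an independent \emph{extra clock} of rate two, and it is closed if this clock rings while it is flagged.

Let $Z_k$ be the set of ports in $P_k$ whose ordinary clock does not ring during phase $k$. We can reach the same final configuration in another order. We first close $P_k\setminus Z_k$, which is a decimation by the factor $A_k$. We then perform the extra closings in $Z_k$ chronologically. This order is admissible, because each extra closing is decided by outcomes that are already known.

\emph{Masses.} Each $x\in P_k$ carries a measure $\m_x$ on $\La$, with $\m_x=\delta_x$ for $k=0$. The masses are updated as follows. We color the $k$-boxes independently and uniformly with $\lceil\sigma_k^3\rceil$ colors. We close $P_k\setminus Z_k$ in \emph{stages}, one color at a time.

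Call a port $x$ \emph{regular} if $\abs{S_{xx}}\le\frac13$ and $\abs{S_{xy}}\le\kappa_k$ for all other ports $y$. At the start of a stage, consider a box of the current color, and let $B$ be its set of regular ports. Among the kernels $0\le\tilde h\le h_{B,A_k-1}$ that vanish for $\abs{x-z}>\ell'_{k+1}/2$ and satisfy
\begin{equation}\label{spread}
\sum_{z\in D}\tilde h(x,z)\le A_k^{-4/3+7\eps}\quad\text{for all $x$ and all squares $D$ of side $4\ell'_k$},
\end{equation}
we choose measurably one with the largest sum of entries. Each surviving $x\in B$ receives the new mass
\[
A_k\sum_z\tilde h(x,z)\m_z .
\]
The other survivors in the box receive the mass zero.

\emph{Pruning.} At the end of phase $k$ we close all ports with $\m_x(\La)<\sigma_{k+1}^{-1/8}e^{s_{k+1}}$. The remaining ports form $P_{k+1}$.

\smallskip
By induction, for $x\in P_k$ the measure $\m_x$ is supported in the $(k-1)$-box of $x$, within distance $\ell'_k$ of $x$. Moreover,
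\begin{equation}\label{mass}
\sigma_k^{-1/8}e^{s_k}\le\m_x(\La)\le e^{s_k},\qquad\m_x(D)\le e^{s_k}(\lambda/\ell_k)^2e^{7\eps s_k}
\end{equation}
for squares $D$ of side $\lambda$. The last bound comes from \eqref{spread}.

Let $\nu=\sum_{x\in P_k}\m_x$. For every nonrandom set $D$,
\begin{equation}\label{moments}
\E\nu(D)\le p\abs D,\qquad\E\nu(D)^2\le(p\abs D)^2+2e^{s_k}p\abs D .
\end{equation}
Indeed, a stage does not increase the conditional mean of $\nu(D)$. Since the clocks are independent, the conditional variances in phase $k$ add up to at most $e^{s_{k+1}}p\abs D$ on average. Extra closings and pruning only remove mass.

\subsection{A priori estimates}

\begin{lemma}\label{apriori}
At all times $\E\sum_{x\in P}\abs{S_{xx}}^2\le\lambda^{-c}N(\sigma)$, and
\begin{equation}\label{mismatch}
\int\E\,\#\{x\in P:\abs{S_{xx}}>\tfrac14\}\,\frac{\dd\sigma}{N(\sigma)}\le\lambda^{-c}.
\end{equation}
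Consider the configuration at time $\sigma_k$, or any admissible configuration obtained from it by closing ports. For $\ell$ between $\lambda$ and the side of $\La$ it satisfies
\begin{gather}
\E\Psi^{\theta_*}\le C\kappa_k^8N_k,\qquad\E\,\#\{\text{irregular ports}\}\le C\kappa_k^5N_k,\label{irregular}\\
\E\sum_{x\in P}\sum_yT_{xy}\min\{1,\abs{x-y}^2/\ell^2\}\le C\sigma_kN_k(\ell_k/\ell)^{3/2},\label{range}\\
\E\sum_{x\in P}\ \sum_{y\text{ outside the $k$-box of }x}T_{xy}\le C\sigma_kA_k^{-1.1}N_k .\label{exit}
\end{gather}
\end{lemma}

\begin{proof}
Let $b=e^{-\beta\sigma_k/2}$. In the row of an unflagged port, the entries $T_{\gamma y}>b$, $y\in P$, have sum at most $\sigma_k^{-\beta}b^{-\theta_k}=\sigma_k^{-\beta/2}$. So \eqref{ren3} applies to it. Flagged ports are closed at rate three, and \eqref{ren1} applies to them. Thus $z=\E\Psi^{\theta_*}/N$ satisfies
\[
\dot z\le-\tfrac12z+Ce^{-\beta\theta_*\sigma/4}.
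\]
Further closings, including pruning, do not increase $z$. With Lemma~\ref{start} we get the first bound in \eqref{irregular}. The second follows, since an irregular port has $\Psi_x^{\theta_*}\ge\kappa_k^3$.

Let $z_1=4z+\E\sum_P\abs{S_{xx}}^2/N$. By \eqref{ren1} and \eqref{ren2}, pruning does not increase $z_1$, and
\[
\dot z_1\le-\frac2N\,\E\sum_{x\text{ flagged}}\abs{S_{xx}}^2+Ce^{-\beta\theta_*\sigma/4}.
\]
This proves the first two assertions.

Since $\eta\le C\sigma_0p$, \eqref{range} follows from \eqref{tail}. For \eqref{exit}, the conductances of length at most $\ell_k$ contribute at most the number of ports within $\ell_k$ of the boundary of a box. This has mean at most $CN_k\ell_k/L_k$. For lengths in $[\ell,2\ell]$, where $\ell_k\le\ell\le L_k$, we apply \eqref{tail} to the $2\ell$-neighborhood of these boundaries, getting $C\sigma_kN_k(\ell/L_k)(\ell_k/\ell)^{3/2}$. Longer conductances are covered by \eqref{range}. Summing over dyadic $\ell$ gives $C\sigma_kN_k\ell_k/L_k$.
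\end{proof}

\subsection{Persistence of the long conductances}
In this subsection and the next we fix $j$, and we drop the index $j$ from $\sigma,s,A,\ell',R,R^\perp$. A \emph{horizontal tile} is a dyadic $R\times R^\perp$ rectangle, and a \emph{vertical tile} is a dyadic $R^\perp\times R$ rectangle. For either tiling we set
\[
W^0_{xy}=\sum_{\text{tiles }\cT}\m_x(\cT)\m_y(\cT),\qquad n_0=pRR^\perp,\qquad\cW=n_0\,p\abs\La .
\]
Note that $R^\perp\ge\lambda e^{s/3}$ and $n_0\ge\sigma e^s$. By \eqref{moments}, $\E\sum W^0_{xy}\le3\cW$ at each time $\sigma_k\le\sigma$.

\begin{lemma}\label{links}
Call a pair $x\ne y$ in $P_j$ \emph{weak} if $T_{xy}<A^{-1+2\eps}e^{-s}W^0_{xy}/n_0$. For either tiling,
\[
\E\sum_{\text{weak pairs}}W^0_{xy}\le C\sigma^{-1/2}\cW .
\]
\end{lemma}

\begin{proof}
Call a pair \emph{far} if the $(j-1)$-boxes of its two sites are at distance at least $R/\sigma$. Applying \eqref{moments} to pieces of tiles of length $CR/\sigma$, we see that the other pairs have expected total weight at most $C\cW/\sigma$. Set
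\[
u=\eps\log A,\qquad T_*=\sigma^{20}(\lambda/R)^{3/2}/n_0,\qquad Y_{xy}=T_{xy}/T_* .
\]
From time $\sigma_0$ to time $\sigma$ we follow the quantity
\[
\cD=\E\sum_{\text{far pairs of open ports}}\Phi(W_{xy},Y_{xy}),
\]
with weights $W$ specified below. By \eqref{tail}, every admissible configuration satisfies
\begin{equation}\label{surplus}
\E\sum_{\text{far pairs}}Y_{xy}\le\sigma^{-17}\cW .
\end{equation}
By \eqref{Phi}, lowering any of the weights, or replacing $\Phi$ by $\Phi_+$, increases $\cD$ by at most this amount.

Closing a port removes the pairs that contain it. By Lemma~\ref{moves}(i), it does not increase the means of the other terms. So pruning increases $\cD$ by at most $\sigma^{-17}\cW$. We perform the extra closings of a phase after the decimation. They occur at rate at most two per port, so they increase $\cD$ by at most $4(\log A_k)\sigma^{-17}\cW$. It remains to consider the initial value and the decimations.

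Initially let $W_{xy}=1$ if $x,y$ lie in the same tile, and $W_{xy}=0$ otherwise. To estimate the term $(x,y)$ we move $x$ and $y$ first. We have $\log R\asymp\sigma$ and $T_*\le\sigma^C\lambda^2R^{-3}$. By Lemma~\ref{start} and Proposition~\ref{kernel}(iii), at this point $Y_{xy}\ge\sigma^{-C}$, except for a fraction $C/\sigma$ of the pairs of sites in a tile. The exceptional terms are at most $u\le\sigma$. Lemma~\ref{moves}(i) now gives $\cD\le C\cW\log\sigma$ at time $\sigma_0$.

Let $k_0$ be the first index with $\sigma_{k_0}\ge\sqrt\sigma$. For $k\le k_0$ we use the initial weights multiplied by $e^{2s_k}$. A pair survives the decimation in phase $k$ with probability $A_k^{-2}$, and
\[
A_k^{-2}\Phi(A_k^2W,Y)\le\Phi(W,Y)+2W\log A_k .
\]
Hence $\cD\le C\sqrt\sigma\,\cW$ at time $\sigma_{k_0}$. The tiles are unions of $(k_0-1)$-boxes. So at this time $W^0\le W$, by \eqref{mass}, and from now on we use $W=W^0$.

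Let $k_0\le k<j$, and consider one stage of phase $k$. A far pair lies in two different $k$-boxes, and being far depends only on these boxes. There are three kinds of pairs.
\begin{enumerate}[(a)]
\item If neither box has the current color, the mean of the term does not increase.
\item If both have the current color, we bound the new term by $uW_{xy}$. Two given boxes have the same color with probability at most $\sigma_k^{-3}$, and $u\le\sigma_k^2$. So these pairs cost at most $C\cW$ in the whole phase.
\item If only the box of $x$ has the current color, then the new weight is at most $A_k\sum_zh_{B,A_k-1}(x,z)W_{zy}$. For each such box and each $y$ we decimate $B$ first and apply Lemma~\ref{gain} with $U=C\sigma$. Lemma~\ref{moves}(i) takes care of the other closings.
\end{enumerate}
The expected weight between two given boxes does not increase from stage to stage. Therefore the terms $CW_z\log U$ in Lemma~\ref{gain} add up to at most $C\cW\log\sigma$ over the phase.

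We now estimate the last term in Lemma~\ref{gain}. The part of a tile within distance $\ell'_k$ of a site is covered by $C\ell'_kR^\perp/\lambda^2$ squares of side $\lambda$. So by \eqref{mass} we may take
\[
\bar W=A_ke^{2s_k}\min\{1,\,e^{8\eps\sigma_k}R^\perp/\ell_k\}.
\]
We only need pairs of ports whose $k$-boxes meet a common tile. Their expected number is at most $p^2e^{-2s_k}\abs\La R\max\{R^\perp,L_k\}$. The total error is therefore at most
\[
\kappa_k^{1/10}A_k^3e^{8\eps\sigma_k}\cW\le\cW .
\]

Thus each phase $k\ge k_0$ increases $\cD$ by at most $C\cW\log\sigma$. There are at most $C\log\sigma$ phases, so $\cD\le C\sqrt\sigma\,\cW$ at time $\sigma$. Since $(\lambda/R)^{3/2}\asymp e^{-s}A^{-1+3\eps}$, a weak far pair has $Y_{xy}<e^{-u}W_{xy}$, and then $\Phi=uW_{xy}$. As $u\asymp\sigma$, the lemma follows from \eqref{Phi} and \eqref{surplus}.
\end{proof}

\subsection{Spreading of the walk}
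Let $\hat T$ be conductances on $P_j$ which vanish between different $j$-boxes. Inside the boxes we allow two choices: the values of $T$ at time $\sigma_j$, or, in each box, the values of $T$ at the start of its stage. Let $\hat L$ be the graph Laplacian of $\hat T$, and let $\hat h=(1+n\hat L)^{-1}$, where $A/2\le n\le2A$. This matrix is symmetric and stochastic.

\begin{lemma}\label{spreading}
There is a kernel $0\le h_1\le\hat h$ which satisfies \eqref{spread} with $k=j$, such that
\[
\E\sum_{x,z}(\hat h-h_1)(x,z)\le C\sigma^{-1/8}N_j .
\]
\end{lemma}

\begin{proof}
Pairs with $W^0_{xy}>0$ lie in one $j$-box. For the second choice of $\hat T$ we also call such a pair weak if $\hat T_{xy}<T_{xy}/4$. Then $\abs{\dd S_{xy}}^2\ge T_{xy}/4$. By Lemma~\ref{moves}(ii) and \eqref{exit}, the additional weak pairs have expected total weight at most $C\sigma A^{-0.1}\cW$. So the conclusion of Lemma~\ref{links} still holds.

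Fix $x$ and let $f^x=\hat h(x,\cdot)$. Pairing the equation $(1+n\hat L)f^x=\delta_x$ with $\log f^x$, we get
\begin{equation}\label{energy}
2\sum_{z,z'}\hat T_{zz'}\bigl(\sqrt{f^x_z}-\sqrt{f^x_{z'}}\bigr)^2\le\langle\hat Lf^x,\log f^x\rangle\le\frac{\log L_j^2}n\le\frac{C\sigma}A .
\end{equation}

Consider the space of pairs $(z,a)\in P_j\times\La$, with the measure $\m(z,a)=\m_z(\{a\})$. Let $\cA_1$ and $\cA_2$ be the conditional expectations given the horizontal and the vertical tile of $a$. We regard $f^x$ as a function on this space, and we claim that
\begin{equation}\label{invariant}
\E\sum_x\norm{f^x-\cA_if^x}_{L^1(\m)}\le C\sigma^{-1/4}p\abs\La,\qquad i=1,2 .
\end{equation}
Call a tile \emph{light} if $\nu(\cT)<\sigma^{-1/4}n_0$. Since $\sum_xf^x=1$, light tiles contribute at most $2\sigma^{-1/4}p\abs\La$. The other tiles contribute at most $\sum_x\sum_{z,z'}J_{zz'}\abs{f^x_z-f^x_{z'}}$, where
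\[
J_{zz'}=\sum_{\cT\text{ not light}}\frac{\m_z(\cT)\m_{z'}(\cT)}{\nu(\cT)}\le\frac{\sigma^{1/4}W^0_{zz'}}{n_0},\qquad\sum_{z'}J_{zz'}\le e^s .
\]
By Lemma~\ref{links}, weak pairs contribute at most $C\sigma^{-1/4}p\abs\La$ on average. On the other pairs $J\le4\sigma^{1/4}A^{1-2\eps}e^s\hat T$. By the Cauchy--Schwarz inequality and \eqref{energy}, they contribute at most $Ce^s\sigma A^{-\eps}$ for each $x$. Since $e^sN_j=p\abs\La$, this proves \eqref{invariant}. The same bound follows for $f^x-\cA_2\cA_1f^x$.

The measure $(\cA_2\cA_1f^x)\m$ is obtained from $f^x\m$ in two steps. We resample $(z,a)$ according to $\m$ within the horizontal tile of $a$, and then within the vertical tile of the new point. Let $r=\max\{R^\perp,\ell'\}$. We cut the horizontal tiles into dyadic blocks $r\times R^\perp$, and the vertical tiles into dyadic blocks $\min\{R^\perp,\ell'\}\times\ell'$. Call a block $D$ \emph{crowded} if $\nu(D)>\sigma p\abs D$. Each block has $p\abs D\ge e^s$. So, by \eqref{moments}, the crowded blocks have expected total mass at most $Cp\abs\La/\sigma$.

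We discard the trajectories in which a step uses a light tile or ends in a crowded block. Since $\sum_xf^x\m=\m$ is invariant under both steps, the total discarded mass has mean at most $C\sigma^{-1/4}p\abs\La$. Let $\phi^x\m$ be what remains.

For $a$ to end in a given dyadic square of side $\ell'$, the first step must end in the dyadic vertical strip of width $r$ that contains this square. The mass that $\phi^x\m$ gives to the square is therefore at most
\[
e^s\cdot\sigma^{5/4}\frac rR\cdot\sigma^{5/4}\frac{\min\{R^\perp,\ell'\}\,\ell'}{R^\perp R}=e^s\sigma^{5/2}\Bigl(\frac{\ell'}R\Bigr)^2\le Ce^s\sigma^{5/2}A^{-4/3+6\eps}.
\]
We define
\[
h_1(x,z)=\frac1{\m_z(\La)}\sum_a\m(z,a)\min\{f^x_z,\phi^x(z,a)\}.
\]
Both assertions follow, because $\m_z(\La)\ge\sigma^{-1/8}e^s$ and $\m_z$ is supported within distance $\ell'$ of $z$.
\end{proof}

\subsection{Survival of the ports}

\begin{lemma}\label{entropy}
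Let $a_k=\E\Psi^{\theta_k}/N_k$, evaluated at time $\sigma_k$. Then $a_k\le\sigma_k^{-2\beta}$.
\end{lemma}

\begin{proof}
By H\"older's inequality, if $\E\Psi^\theta\le aN_k$ at time $\sigma_k$, with $a\le1$, then
\begin{equation}\label{interpolate}
\E\Psi^{\theta'}\le2a^{\theta'/\theta}N_k\quad\text{for }\theta'\le\theta .
\end{equation}
So the case $k=0$ follows from Lemma~\ref{start}. We assume the bound for $k$, and we drop the index $k$ from $\sigma,\theta,A,\kappa,\ell'$.

By \eqref{ren1} it suffices to estimate $\Psi^\theta$ after the decimation. By \eqref{irregular}, the terms containing $\varphi$ contribute at most $CA\kappa^8N_{k+1}$. The rows of the ports that are irregular at time $\sigma$ contribute at most $C\kappa^5N_{k+1}$.

Let $B$ be the set of ports of a $k$-box that are regular at time $\sigma$. To estimate their rows, we decimate $B$ first. Let $e_y=\sum_{x\notin B}T_{xy}$. By \eqref{closing}, the sum of $e_y$ over the open $y\in B$ is a supermartingale during this decimation. By Lemma~\ref{moves}(ii), the entries outside $B$ and all later closings contribute at most $Ce_y$ to $O_y^\theta$ on average, at the price of a constant factor in the remaining part. By \eqref{irregular} and \eqref{exit}, these contributions add up to at most $C\sigma A^{-0.1}N_{k+1}$.

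It remains to estimate, for $y\in B$ conditioned to survive, the transport of the column $\chi=S_{\cdot y}$ in $B\setminus\{y\}$. We split $\chi$ into the bands $A^{-i-1}<\abs{\chi_x}^2\le A^{-i}$, $0\le i<1/\delta$, and a remainder with $\abs{\chi_x}^2\le e^{-\sigma}$. Transport is linear, so we can apply Lemma~\ref{compare}(i) to each of these boundedly many parts. We have $\sqrt\kappa\le A^{-2}$ and $e^{-\sigma\theta}=1/\sigma$. Also $h_{B\setminus\{y\},2A-2}\le\hat h$, with the first choice of $\hat T$ and $n=2A-2$. We obtain
\[
\E\sum_x\abs{\chi'_x}^{2+2\theta}\le CA^\theta\sum_x(\hat h\hat T)_{xy}^{1+\theta}+CA^{-\theta}O_y^\theta+C/\sigma .
\]

Let $T_1$ be the part of $\hat T$ of length at most $\ell'$, and let $h_1$ be given by Lemma~\ref{spreading}. The matrix $\hat h\hat T-h_1T_1$ has entries in $[0,1]$. By that lemma and \eqref{range}, their sum has mean at most $C\sigma^{-1/8}N_k$. By Jensen's inequality and \eqref{spread},
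\[
\sum_x(h_1T_1)_{xy}^{1+\theta}\le A^{-5\theta/4}\sum_{x,z}h_1(x,z)T_{zy}^{1+\theta}\le A^{-5\theta/4}O_y^\theta .
\]
We sum over $y$, with the survival probability $1/A$. Since $A^\theta=\sigma^\delta$, at time $\sigma_{k+1}$ we have
\[
\E\Psi^\theta/N_{k+1}\le C\sigma^{-\delta/4}a_k+C\sigma^{\delta-1/8}\le C\sigma^{-2\beta-\delta/4}.
\]
Finally, $\theta_{k+1}/\theta_k\ge1/(1+\delta)$ and $2\beta+\delta/4>2\beta(1+\delta)$. So \eqref{interpolate} gives the bound for $k+1$ if $\lambda$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{survival}]
The expected total mass $\E\nu(\La)$ starts at $p\abs\La$. We estimate the fraction of this amount that is lost in phase $k$.

\emph{Updating the masses.} Take the second choice of $\hat T$, and $n=A_k-1$. By \eqref{mass}, the lost fraction is at most $\E\sum(\hat h-\tilde h)/N_k$. In the definition of $\tilde h$, one competitor is $\min\{h_1,h_{B,A_k-1}\}$ restricted to $\abs{x-z}\le\ell'_{k+1}/2$. Its entries fall short of those of $\hat h$ for three reasons.
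\begin{enumerate}[(a)]
\item Replacing $\hat h$ by $h_1$ costs at most $C\sigma_k^{-1/8}N_k$.
\item Counting measure is stationary for the walk defined by $\hat T$. So killing costs at most $A_k$ times the sum of the number of irregular ports and the conductance leaving the boxes. We sum \eqref{irregular} and \eqref{exit} over the stages, and get at most $C\sigma_k^4A_k^{-0.1}N_k$.
\item We apply the inequality $1-\hat h\le A_k\hat L$ to the functions in \eqref{tent}. By \eqref{range}, restricting the range costs at most $C\sigma_k^4A_k(\ell_k/\ell'_{k+1})^{3/2}N_k\le A_k^{-\eps}N_k$.
\end{enumerate}
The lost fraction is thus at most $C\sigma_k^{-1/8}$.

\emph{Extra closings.} A port closed by its extra clock at time $\sigma$ belongs to $Z_k$ with probability $e^{\sigma-\sigma_{k+1}}$, and its new mass is at most $e^{s_{k+1}}$. So the lost fraction is at most
\[
2\int_{\sigma_k}^{\sigma_{k+1}}\E\,\#\{\text{flagged ports}\}\,\frac{\dd\sigma}{N(\sigma)} .
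\]
Unflagged ports have $\varphi(S_{xx})=0$. Hence \eqref{ren1} gives
\[
\frac\dd{\dd\sigma}\frac{\E\Psi^{\theta_k}}N\le C_1\theta_k\frac{\E\Psi^{\theta_k}}N-\frac1{2N}\,\E\sum_{x\text{ flagged}}\Psi_x^{\theta_k}.
\]
By Lemma~\ref{entropy}, the ports with $\Psi_x^{\theta_k}>\sigma_k^{-\beta}$ therefore contribute at most $4\sigma_k^{\beta+C_1\delta}a_k\le4\sigma_k^{-\beta/2}$. The other flagged ports are covered by \eqref{mismatch}.

\emph{Pruning.} The lost fraction is at most $\sigma_k^{-1/8}$.

The times $\sigma_k$ grow geometrically from $\log\lambda$. So the sum of all these losses is less than $\frac12$ if $\lambda$ is large. By \eqref{mass}, $\E\abs{P_k}\ge e^{-s_k}\E\nu(\La)\ge N_k/2$. The theorem now follows from the first assertion of Lemma~\ref{apriori}.
\end{proof}

\section{Absolutely continuous spectrum}\label{secac}

In this section we deduce Theorem~\ref{main} from Theorem~\ref{survival}. We fix $\lambda\ge\lambda(I)$.

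\subsection{The self-energy in infinite volume}
For a configuration $w$ let
\[
F_x=\frac{\Sigma_x-\bar w_*}{\Sigma_x-w_*}.
\]
This is the value that $S_{xx}$ takes if $w_x$ is replaced by $w_*$. Let $F_x^V$ be its value when $w=-\lambda\omega$ on a finite set $V$ and $w=i\lambda$ elsewhere. By Lemma~\ref{moves}(i), $F_x^V$ is a bounded martingale in $V$. Its limit $F_x^\infty$ does not depend on $\omega_x$.

\begin{proposition}\label{nonreal}
For every $E\in I$ we have $\P\{\abs{F_0^\infty}<1\}>0$.
\end{proposition}

\begin{proof}
Suppose $\abs{F_0^\infty}=1$ almost surely. We choose a square $V$ centered at $0$ such that $\Delta_x=\abs{F_x^\infty-F_x^{x+V}}$ has mean at most $\frac1{100}$.

Take the configuration of Theorem~\ref{survival}, and let $\mathcal F$ be generated by the moves and the auxiliary randomness used to construct it. Then $F_x=\E[F_x^\infty\mid\mathcal F]$. Call $x\in P_k$ \emph{isolated} if $x+V\subset\La$ and $x+V$ contains no other point of $P_k$. On this event $F_x^{x+V}$ is $\mathcal F$-measurable, so
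\[
1-\abs{F_x}\le1-\abs{F_x^{x+V}}+\abs{F_x^{x+V}-F_x}\le2\,\E[\Delta_x\mid\mathcal F].
\]
The event $x\in P_k^0$ is independent of $\Delta_x$. Hence
\begin{equation}\label{contra}
\E\sum_{x\text{ isolated}}(1-\abs{F_x})\le2\sum_x\E\bigl[\one\{x\in P_k^0\}\Delta_x\bigr]\le\tfrac1{50}N_k .
\end{equation}

If $k$ and then $\La$ are large, the expected number of points of $P_k$ that are not isolated is at most $N_k/20$. A port with $\abs{S_{xx}}\le\frac12$ has $\abs{F_x}\le\frac23$, because $\abs{w_x-w_*}=\eta$. By Theorem~\ref{survival}, the left side of \eqref{contra} is at least $N_k/15$. This is a contradiction.
\end{proof}

\subsection{The spectral measures}
The last step follows arguments of Simon and Wolff \cite{SW} and of Jak\v si\'c and Last \cite{JL}; a similar argument concludes \cite{O1}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G(x,y;z)$ be the Green's function of $H_{\omega,\lambda}$, and write
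\[
G(0,0;z)=(\Sigma(z)+\lambda\omega_0)^{-1},\qquad\Im z>0 .
\]
The function $-\Sigma$ is Herglotz and does not depend on $\omega_0$. Let $F(z)=(\Sigma(z)-\bar w_*)/(\Sigma(z)-w_*)$. Averaging $F(z)$ over the variables outside a finite set $V$ replaces each of these potentials by $-i\lambda$ \cite{Ll}. The Green's function on $\Gamma$ for the potential $-i\lambda\one_\Gamma$ has a symbol bounded by $\eta$. By dominated convergence, its kernel tends to that of \eqref{Gbar} as $z\to E+i0$. Hence
\[
\E[F(E+i0)\mid\omega_x,\ x\in V]=F_0^V
\]
whenever $\Sigma(E+i0)$ exists almost surely, which is the case for almost every $E$. For such $E\in I$ we get $F(E+i0)=F_0^\infty$. By Proposition~\ref{nonreal}, $\Im G(0,0;E+i0)>0$ with positive probability.

By ergodicity, for almost every $E\in I$ there is almost surely some $x\in\Gamma\setminus\{0\}$ with $\Im G(x,x;E+i0)>0$. Fix $x$. The restriction of $G$ to $\{0,x\}$ has the form
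\[
\bigl(M+\lambda\operatorname{diag}(\omega_0,\omega_x)\bigr)^{-1},
\]
where $M$ is symmetric, $\Im M\le0$, and $M$ does not depend on $\omega_0,\omega_x$. The function $G(0,x;z)$ is not identically zero, since its leading term as $z\to i\infty$ counts the shortest paths from $0$ to $x$. So $M_{12}(E+i0)$ is finite and nonzero for almost every $E$. At such an energy
\[
\Im\Sigma=\langle v,(\Im M)v\rangle,\qquad v=\bigl(1,\,-M_{12}/(M_{22}+\lambda\omega_x)\bigr).
\]
If $\Im M\ne0$, this vanishes for at most one value of $\omega_x$. Since $\Im G(x,x;E+i0)>0$ forces $\Im M\ne0$, Fubini's theorem shows that, almost surely, $\Sigma(E+i0)$ is finite and nonreal for almost every $E\in I$.

Let $\mathcal N\subset I$ be the exceptional set of energies. It has measure zero and does not depend on $\omega_0$. On $I\setminus\mathcal N$ the boundary value $G(0,0;E+i0)$ is finite and has positive imaginary part. So on this set the spectral measure $\mu_0$ of $\delta_0$ is equivalent to Lebesgue measure. By spectral averaging \cite{SW}, the average of $\mu_0$ over $\omega_0$ is absolutely continuous. Thus $\mu_0(\mathcal N)=0$ almost surely. By translation invariance, the same conclusions hold at every site of $\Gamma$.

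It remains to show that $\ell^2(\Gamma)$ is cyclic. The orthogonal complement of the cyclic subspace is invariant and consists of functions vanishing on $\Gamma$. It is therefore invariant under $-\Delta$. If $\psi$ belongs to it, then $(-\Delta)^n\psi$ vanishes on $\Gamma$ for all $n\ge0$. In Fourier variables, for almost every $k$,
\[
\sum_{k'\in k+\{0,\pi\}^2}(4-2\cos k'_1-2\cos k'_2)^n\,\hat\psi(k')=0\quad\text{for all }n\ge0 .
\]
The four energies in this sum are distinct for almost every $k$, so $\psi=0$. Hence the spectrum of $H_{\omega,\lambda}$ in $I$ is purely absolutely continuous.
\end{proof}

\end{document}
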